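# An exponential query gap between higher-order quantum computation and quantum circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A higher-order quantum program takes quantum operations as arguments. Suppose it conserves probability for every choice of arguments. Can a circuit reproduce it with a comparable number of calls? We show that it cannot, even on standard Boolean oracles, and we determine the worst-case overhead: T calls without a definite causal order can be worth 2^Θ(T) ordinary quantum queries. We also give a total search problem on N bits that takes polylog N calls in the first model and Ω(N/log²N) in the second. For total Boolean functions and unitary processes we prove a power 3/2 separation. As a consequence, the unit-sphere semantics underlying Lambda-S₁ contains second-order programs with no efficient compilation to circuits.

## 1. The question and the results

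Lambda-S₁ [DM] and its realizability model [DGMV] certify a program by checking that it keeps states on the unit sphere. At first order this is the right criterion: the programs of type ♯𝔹 → ♯𝔹 are exactly the isometries. At second order, programs take quantum operations as arguments. Does conservation of norm still mean that a circuit can run the program?

This is a form of the question of Chiribella, D'Ariano, Perinotti and Valiron [CDPV] about the power of higher-order quantum computation. The most general probability-conserving ways to use T operations are the *processes*, also called supermaps or process matrices [CDPV, OCB]. They need not use the operations in any definite order.

Let Q(f) be the bounded-error quantum query complexity of f. Let Q^Gen(f) be the least number of oracle calls with which a process computes f.

### Previous results

- Abbott, Mhalla and Pocreau [AMP24] defined Q^Gen. They showed that quantum control of the order of queries gives no advantage. They also showed that the polynomial method bounds Q^Gen, so the gap for total functions is at most quartic, up to logarithms. They asked whether any asymptotic separation exists, and what purifiable processes can do.
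- The best separation I know of is 3 versus 4 exact quantum queries [AMP25]. That paper also separates deterministic processes from *classical* decision trees, by the power 1.26.
- Quantum control of the order of T unitaries can be simulated with T² calls [MB]. The known exponential lower bounds for simulating the quantum switch, such as [B+], need non-unitary channels.
- Shmueli [Sh] solves NP problems in a model where the process is built from the instance and need only be valid under a promise. In the query model the process is fixed and must be valid for all operations in its slots. There, unique search still needs Ω(√N) calls, by the polynomial method.

### New results

**Theorem 1.**

(a) For every m there is a partial Boolean function f that a process with O(m) slots computes without error, while Q(f) = Ω(2^{m/9}).

(b) Every partial Boolean function satisfies Q(f) = O(3^{Q^Gen(f)}).

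Thus the largest value of Q(f) subject to Q^Gen(f) ≤ T is 2^Θ(T). The inputs in part (a) are very long. The next theorem shows that a superpolynomial gap does not depend on this.

**Theorem 2.**

(a) For all large m divisible by 3, there is a partial Boolean function f on 2^{O(m³)} bits with Q(f) ≥ 2^{√m/4} that a process with O(m) slots computes without error. The process is described by an explicit poly(m)-size circuit of XOR gates and coin flips.

(b) For infinitely many N there is a search problem on {0,1}^N, with a solution for every input, that a process with O(log⁶N) slots solves with certainty. Every bounded-error quantum algorithm for it makes Ω(N/log²N) queries.

A process is *unitary*, or pure, if it turns unitary operations, possibly acting on ancillas, into a unitary operation. This is the class singled out by the purification postulate [AFNB].

**Theorem 3.** There are total Boolean functions F computed without error by unitary processes with T slots, for arbitrarily large T, such that Q(F) ≥ T^{3/2}/polylog T.

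Section 9 gives the consequence for the λ-calculus.

### Method

We construct systems of m parity equations in the oracle bits for which exactly a 2^{-m} fraction of the candidates are solutions, for every oracle. Selecting the solutions then conserves probability, so it is a valid process. The cancellation behind this generalizes the process of Baumeler, Feix and Wolf [BFW].

The resulting search problem resembles that of Yamakawa and Zhandry [YZ], which is quantumly easy. We show that ours is hard by combining Zhandry's purified oracle [Zh] with a list-decoding argument.

## 2. The model

For x ∈ {0,1}^𝒜, the oracle O_x|a,b⟩ = |a,b⊕x_a⟩ acts on a space H. For a linear map Λ on operators, let J(Λ) = Σ_{i,j} |i⟩⟨j| ⊗ Λ(|i⟩⟨j|).

A *T-slot process* with outcomes z is a family of positive semidefinite operators W_z on (H⊗H)^{⊗T} such that

$$\sum_z \operatorname{Tr}\big[W_z\,(J(\Lambda_1)\otimes\cdots\otimes J(\Lambda_T))\big]=1 \tag{1}$$

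for all quantum channels Λ₁,…,Λ_T. The summands are the outcome probabilities. The process computes f if, with O_x in every slot, it outputs f(x) with probability at least 2/3 for all x in the domain of f.

This is the model of [AMP24]. Their phase oracle and our bit oracle simulate each other with one call inside a slot.

We use two standard results.

**Hybrid argument [BBBV].** Suppose two inputs differ only on a set R, and the final states of a q-query algorithm on them are at distance at least γ. Run the algorithm on the first input and measure the address of a uniformly random query. The result lies in R with probability at least γ²/(4q²).

**Adversary bound [HLS, Re, LMRSS].** For a partial Boolean function f, let Δ_a(x,y) = 1[x_a ≠ y_a]. Then

$$Q(f)=\Theta\Big(\max_\Gamma \frac{\|\Gamma\|}{\max_a\|\Gamma\circ\Delta_a\|}\Big).$$

Here Γ ranges over nonzero real symmetric matrices on the domain of f that vanish when f(x) = f(y), and ∘ is the entrywise product. The composition theorem for this bound shows that the XOR of n copies of f needs Ω(nQ(f)) queries.

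## 3. Processes that solve parity equations

A *system* consists of:

- a finite 𝔽₂-vector space Θ of candidates and a linear map ℓ: Θ → 𝔽₂^m;
- labels g₁,…,g_T that span 𝔽₂^m;
- address maps a₁,…,a_T: Θ → 𝒜, with a₁(θ),…,a_T(θ) distinct for each θ.

A candidate θ is a *solution* for x if

$$\sum_{k=1}^T x_{a_k(\theta)}\,g_k=\ell(\theta). \tag{2}$$

For s ∈ 𝔽₂^m put S_s = {k : ⟨s,g_k⟩ = 1}. The system is *cancelling* if for every s ≠ 0 there is v_s ∈ Θ such that

$$\langle s,\ell(v_s)\rangle=1,\qquad a_k(\theta+v_s)=a_k(\theta)\quad\text{for all }\theta\text{ and all }k\in S_s. \tag{3}$$

**Lemma 4.** For a cancelling system there is a T-slot process that outputs a solution with certainty on every x.

*Proof.* The outcomes are the pairs (θ,o) with o ∈ {0,1}^T and Σ o_k g_k = ℓ(θ). Define the nonnegative diagonal operators

$$W_{\theta,o}=\frac{2^m}{|\Theta|}\bigotimes_{k=1}^T\Big(|a_k(\theta),0\rangle\langle a_k(\theta),0|\otimes\big(I\otimes|o_k\rangle\langle o_k|\big)\Big).$$

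Take arbitrary channels Λ_k. Let p_k(b|a) be the probability that the answer qubit of Λ_k(|a,0⟩⟨a,0|) is b, and put β_k(a) = p_k(0|a) − p_k(1|a). Since 1[u=0] = 2^{-m} Σ_s (−1)^{⟨s,u⟩}, the total probability is

$$\frac{2^m}{|\Theta|}\sum_{(\theta,o)}\prod_k p_k(o_k|a_k(\theta))=\sum_s\mathbb E_\theta\Big[(-1)^{\langle s,\ell(\theta)\rangle}\prod_{k\in S_s}\beta_k(a_k(\theta))\Big]. \tag{4}$$

The term s = 0 equals 1. For s ≠ 0, the substitution θ ↦ θ+v_s negates the quantity being averaged, so the term vanishes. This proves (1).

With O_x in every slot, an outcome of positive probability has o_k = x_{a_k(θ)} for all k. Hence θ satisfies (2). ∎

This process is a classical channel from the answers to the addresses. Given o, it picks θ uniformly subject to ℓ(θ) = Σ o_k g_k and sends a_k(θ) to slot k. The map ℓ is onto by (3).

**The Boolean function of a cancelling system.** The input is a pair (x,y) with y ∈ {0,1}^Θ. The promise is that y is constant on the solutions for x, and f(x,y) is that constant.

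**Lemma 5.** A process with T+1 slots computes f without error. A q-query quantum algorithm for f yields a q-query algorithm that finds a solution, for every x, with probability at least 1/(36q²).

*Proof.* Add a slot with label 0 that reads y_θ. It lies in no S_s, so Lemma 4 still applies. Output its answer.

For the second claim, apply the hybrid argument with γ = 1/3 to (x,0) and (x,y), where y is the indicator of the solutions for x. ∎

## 4. List decoding implies quantum hardness

Put E_s(θ) = {a_k(θ) : k ∈ S_s}. The map s ↦ E_s(θ) is injective and sends sums to symmetric differences, written △.

A system is *(q,L,δ)-decodable*, where L ≥ 1, if there is a map D ↦ List(D) from subsets of 𝒜 to subsets of Θ such that:

- List(∅) = ∅, and |List(D)| ≤ L whenever |D| ≤ q;
- for every θ and every D with |D| ≤ q, a uniformly random s satisfies Pr[θ ∉ List(D △ E_s(θ))] ≤ δ.

**Lemma 6.** In a (q,L,δ)-decodable system, a q-query quantum algorithm finds a solution for uniformly random x with probability at most (2q+1)²Lδ.

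*Proof.* Keep x in a separate register, initially in uniform superposition. Use the Fourier basis

$$|D\rangle=2^{-|\mathcal A|/2}\sum_x(-1)^{\sum_{a\in D}x_a}|x\rangle,\qquad D\subseteq\mathcal A .$$

The register starts in |∅⟩. The query operator O fixes |a,+⟩|D⟩ and maps |a,−⟩|D⟩ to |a,−⟩|D△{a}⟩. After j queries the state is therefore supported on sets with |D| ≤ j.

The projector onto the oracles for which θ is a solution commutes with O and acts as

$$\Pi_\theta|D\rangle=2^{-m}\sum_s(-1)^{\langle s,\ell(\theta)\rangle}|D\triangle E_s(\theta)\rangle .$$

On each coset {D△E_s(θ)}_s, it projects onto a single vector whose entries are ±2^{-m/2}.

Let R_θ project onto the sets D with θ ∈ List(D). For ξ supported on |D| ≤ q,

$$\|\Pi_\theta(1-R_\theta)\xi\|\le\sqrt\delta\,\|\xi\|,\qquad \sum_\theta\|R_\theta\xi\|^2\le L\|\xi\|^2. \tag{5}$$

The first bound is Cauchy–Schwarz on each coset that meets the support of ξ, since at most a δ fraction of such a coset survives 1−R_θ. The second is the bound on the list size.

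Define the progress of a state φ by

$$P(\varphi)=\Big(\sum_\theta\|\Pi_\theta R_\theta\varphi\|^2\Big)^{1/2}.$$

It starts at 0 and is unchanged by unitaries on the algorithm's registers.

Let φ be the state before a query, so it is supported on |D| ≤ q−1. Put R′_θ = O R_θ O. Both R_θ and R′_θ are diagonal in the basis |a,±⟩|D⟩, so

$$R'_\theta=R_\theta+(1-R_\theta)R'_\theta-(1-R'_\theta)R_\theta .$$

The operator O is a unitary involution that commutes with Π_θ. Hence the first bound in (5) gives

$$\|\Pi_\theta R_\theta O\varphi\|=\|\Pi_\theta R'_\theta\varphi\|\le\|\Pi_\theta R_\theta\varphi\|+\sqrt\delta\,\|R_\theta O\varphi\|+\sqrt\delta\,\|R_\theta\varphi\| .$$

Take the ℓ₂-norm over θ and use the second bound in (5). This gives P(Oφ) ≤ P(φ) + 2√(Lδ). So the final state φ has P(φ) ≤ 2q√(Lδ).

Let φ_θ be the component of the final state in which the algorithm outputs θ. By (5),

$$\|\Pi_\theta\varphi_\theta\|\le\|\Pi_\theta R_\theta\varphi\|+\sqrt\delta\,\|\varphi_\theta\|.$$

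The success probability Σ_θ‖Π_θφ_θ‖² is therefore at most (2q√(Lδ)+√δ)². ∎

It remains to build systems that are both cancelling and decodable.

## 5. Proof of Theorem 1(a)

### The labels

Fix ε = 1/800 and write χ_s(k) = (−1)^{⟨s,g_k⟩}. Choose T = O(m) labels with |𝔼_k χ_s(k)| ≤ ε for all s ≠ 0. Such small-bias sets have explicit constructions [NN]. Put ĝ_k = (1,g_k) ∈ 𝔽₂^{m+1}.

**Lemma 7.**

(i) For each nonzero w ∈ 𝔽₂^{m+1}, at least 0.49T indices k have ⟨w,ĝ_k⟩ = 1.

(ii) If |A| > T/3, at most one nonzero w is orthogonal to all ĝ_k with k ∈ A.

(iii) Fix B ⊆ [T] and sets Y₁,…,Y_r ⊆ [T] of size at least 0.49T. For all but 800(r+1) values of s, the set A = B△S_s has |A| > T/3 and |A∩Y_i| ≥ |A|/3 for every i.

*Proof.* Every nonzero w has 𝔼_k(−1)^{⟨w,ĝ_k⟩} ≤ ε, which gives (i). It also shows that two distinct nonzero vectors are both orthogonal to ĝ_k for at most (1+3ε)T/4 indices, which gives (ii).

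For (iii), fix Y and put F(k) = 1_Y(k)(−1)^{1_B(k)}. Then

$$|A\cap Y|=|Y|/2-(T/2)\,\mathbb E_k[F(k)\chi_s(k)].$$

Suppose b values of s have |𝔼 Fχ_s| ≥ 1/20. Sum their characters with suitable signs. Cauchy–Schwarz gives (b/20)² ≤ b + εb², so b ≤ 800.

Apply this to [T] and to each Y_i. For every remaining s we get 0.475T ≤ |A| ≤ 0.525T and |A∩Y_i| ≥ 0.22T. ∎

In what follows, an address is *true* for θ if it is one of the a_k(θ), and *false* otherwise. Put A(D,θ) = {k : a_k(θ) ∈ D}. Then

$$A(D\triangle E_s(\theta),\theta)=A(D,\theta)\triangle S_s .$$

### The system

A candidate θ has one bit θ_t for each nonzero t ∈ 𝔽₂^m. Slot k *sees* coordinate t if ⟨t,g_k⟩ = 0, or equivalently ⟨(1,t),ĝ_k⟩ = 1. The address a_k(θ) consists of k and the bits of θ that k sees.

Choose vectors u_t with ⟨t,u_t⟩ = 1, and set ℓ(θ) = Σ_t θ_t u_t. Let v_s be the unit vector at coordinate s. No slot in S_s sees s, so (3) holds.

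### The decoder

Order the coordinates. Two addresses *clash* if they disagree on a coordinate that both see. Let Z(D) contain, for each clashing pair in D, the first such coordinate.

With A = A(D,θ), put θ in List(D) if:

1. |A| > T/3;
2. every t ∈ Z(D) is seen by at least |A|/3 slots in A;
3. every false address in D clashes with a true address in D.

**Claim: |List(D)| ≤ 2|D|³.**

For a listed θ, condition 3 shows that an address in D is true exactly when it agrees with θ on all coordinates of Z(D) that it sees. So the restriction of θ to Z(D) determines the true addresses in D. By Lemma 7(ii), these determine θ up to one bit.

It remains to bound the set 𝒫 of restrictions of listed candidates to Z(D). We use a Shearer-type argument. For z ∈ 𝒫 and t ∈ Z(D), let p_t(z) be the probability that a uniform element of 𝒫 agrees with z at t, given that it agrees at all earlier coordinates. Then ∏_t p_t(z) = 1/|𝒫|.

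For a ∈ D, put w_a(z) = 0 if a disagrees with z. Otherwise let w_a(z) be the product of p_t(z) over those t ∈ Z(D) that a does not see.

Then Σ_z w_a(z) ≤ 1. Indeed, generate a string in coordinate order, copying the coordinates that a sees and sampling the others from the conditional distributions. Abort if the prefix has no extension in 𝒫. The string z is produced with probability w_a(z).

Now let z be the restriction of a listed θ. By condition 2,

$$\prod_{k\in A}w_{a_k(\theta)}(z)\ \ge\ \prod_t p_t(z)^{2|A|/3}=|\mathcal P|^{-2|A|/3}.$$

So some a ∈ D has w_a(z) ≥ |𝒫|^{-2/3}. Summing over z gives |𝒫|^{1/3} ≤ |D|, which proves the claim.

**Failure probability.** Fix θ and D with |D| ≤ q. Let D⁺ be D together with all true addresses. The set D⁺ does not depend on s, and it contains D_s = D△E_s(θ). Hence Z(D_s) ⊆ Z(D⁺).

Apply Lemma 7(iii) with B = A(D,θ) and the sets Y_t = {k : k sees t}, for t ∈ Z(D⁺). These are large enough by Lemma 7(i). For all but 800(q+T)² values of s, conditions 1 and 2 hold for D_s, and every t ∈ Z(D⁺) is seen by a true address in D_s.

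A false address for slot k clashes with a_k(θ), so it disagrees with θ at some t ∈ Z(D⁺). Condition 3 follows.

### Conclusion

The system is (q, 2q³, 800(q+T)²2^{-m})-decodable for every q ≥ 1. For q = Q(f), Lemmas 5 and 6 give

$$\frac1{36q^2}\le 1600\,(2q+1)^2\,q^3\,(q+T)^2\,2^{-m}.$$

Hence q+T = Ω(2^{m/9}). Since T = O(m), Theorem 1(a) follows. ∎

## 6. Proof of Theorem 2

### A system with short addresses

Let m = 3n and keep the same labels. A candidate is a tuple θ = (M₁,…,M_n) of symmetric matrices over 𝔽₂, with rows and columns indexed by 0,…,m. Put

$$a_k(\theta)=(k,\ M_1\hat g_k,\dots,M_n\hat g_k).$$

For each j, write (α,β,γ) = (3j−2, 3j−1, 3j). Define these three coordinates of ℓ(θ) by

$$\ell_\alpha=M_j[0,0],\qquad \ell_\beta=\ell_\alpha+M_j[0,\alpha],\qquad \ell_\gamma=\ell_\beta+M_j[0,\beta]+M_j[\alpha,\beta].$$

Given s ≠ 0, pick j with (s_α,s_β,s_γ) ≠ 0, and put ŝ = (1,s). Let v_s have M_j = ŝŝᵀ and all other matrices zero. For k ∈ S_s we have ⟨ŝ,ĝ_k⟩ = 0, so adding v_s does not change a_k. Also

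$$\langle s,\ell(v_s)\rangle=s_\alpha+s_\beta(1+s_\alpha)+s_\gamma(1+s_\alpha)(1+s_\beta)=1 .$$

So the system is cancelling. All its maps are linear, apart from the constant tag k. Its process is therefore a polynomial-size circuit of XOR gates and coin flips.

Say that addresses (k,u₁,…,u_n) and (k′,u′₁,…,u′_n) *clash* if ⟨ĝ_{k′},u_j⟩ ≠ ⟨ĝ_k,u′_j⟩ for some j. Since the matrices are symmetric, two true addresses never clash.

Put θ in List(D) if |A(D,θ)| > T/3 and every false address in D clashes with at least a third of the true addresses in D.

**Lemma 8.**

(i) For D ≠ ∅, we have |List(D)| ≤ 2^{m/3}|D|^{1+log_{3/2}|D|}.

(ii) Fix θ, B ⊆ [T] and D⁺ ⊆ 𝒜. For all but 800(|D⁺|+1) values of s the following holds: if A(D,θ) = B△S_s and all false addresses of D lie in D⁺, then θ ∈ List(D).

*Proof.* (i) We prune the list, in the spirit of [KRSW]. Let θ be listed. By averaging, for any set of false addresses in D, some true address in D clashes with at least a third of them. So there are r = 1+⌊log_{3/2}|D|⌋ true addresses in D, repetitions allowed, that together clash with all the false ones.

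There are at most |D|^r such sequences. Each determines the true addresses in D, as those that clash with none of its members.

These addresses determine each M_j up to a symmetric matrix whose rows are orthogonal to all ĝ_k with k ∈ A(D,θ). By Lemma 7(ii), those rows lie in {0,w} for a single w. By symmetry, the matrix is 0 or wwᵀ. This leaves at most 2^n candidates.

(ii) For each false address (k,u₁,…,u_n) in D⁺, choose j with w = u_j+M_jĝ_k ≠ 0. This address clashes with a_{k′}(θ) whenever ⟨w,ĝ_{k′}⟩ = 1. Apply Lemma 7(i) and (iii) to these sets of indices k′. ∎

Put q₀ = ⌊2^{√m/4}⌋. By Lemma 8, the system is (q₀,L₀,δ₀)-decodable with

$$L_0=2^{m/3}q_0^{\,1+\log_{3/2}q_0},\qquad \delta_0=800(q_0+1)2^{-m}.$$

For large m,

$$(2q_0+1)^2L_0\delta_0\le 2^{-2m/3+0.11m+O(\sqrt m)}\le 2^{-m/2}. \tag{6}$$

This is less than 1/(36q₀²), so Lemmas 5 and 6 prove part (a).

### Shortening the input

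We replace each bit x_a by an XOR of a few bits of a short table.

Let M = ⌊q₀/T⌋ and N = TM. Choose an odd d = O(m²) with 5^d > 2|𝒜|. There are d-element sets G(a) ⊆ [M], for a ∈ 𝒜, with the following property:

> For every P ⊆ [M] with |P| ≤ M/100, fewer than M addresses a have |G(a)∩P| > d/2.

To see this, choose the sets independently at random. For fixed a and P, the event has probability at most 2^d·100^{-d/2} = 5^{-d}. A union bound gives total failure probability at most 2^M|𝒜|^M 5^{-dM} < 1.

The new address set is [T]×[M]. Replace slot k by d slots, all with label g_k, that read the positions {k}×G(a_k(θ)). The new system is cancelling with the same v_s. It has Td = O(m³) = O(log⁶N) slots, and Lemma 4 solves its search problem.

For a set D of new addresses, let D̃ consist of the old addresses a = (k,…) such that D contains a majority of {k}×G(a). Assign to D the list List(D̃).

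Fix θ and D with |D| ≤ M/200. Then |D̃| ≤ N ≤ q₀, so the list has size at most L₀. Let D′ be D together with all positions read by θ, and put D⁺ = (D′)~. For large m we have |D′| ≤ M/100, so |D⁺| ≤ q₀.

For every s, the set (D△E_s(θ))~ is contained in D⁺. Since d is odd, its membership of a_k(θ) differs from that of D̃ exactly when k ∈ S_s. By Lemma 8(ii), the new system is (⌊M/200⌋,L₀,δ₀)-decodable.

By Lemma 6 and (6), an algorithm with ⌊M/200⌋ = Ω(N/log²N) queries succeeds with probability at most 2^{-m/2}. This proves part (b). ∎

## 7. Proof of Theorem 1(b)

Let (W₀,W₁) be a T-slot process computing f, and put W = W₀+W₁. Every trace-preserving linear map is a complex affine combination of channels. By multilinearity, (1) holds for all such maps.

For an isometry V: H → H⊗K, write |V⟩⟩ = Σ_i |i⟩⊗V|i⟩. By (1), the vector

$$\psi(V_1,\dots,V_T)=\bigoplus_{z=0,1}(W_z^{1/2}\otimes I)\bigotimes_k|V_k\rangle\!\rangle$$

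has norm 1. For operators B_k on the auxiliary spaces K_k, expanding the definitions gives

$$\langle\psi(U)|\textstyle\bigotimes_kB_k|\psi(V)\rangle=\operatorname{Tr}\big[W\bigotimes_kJ(\Phi_k)\big],\qquad \Phi_k(\rho)=\operatorname{Tr}_{K_k}[B_kV_k\rho U_k^\dagger]. \tag{7}$$

For S ⊆ [T], let ψ_x^S be the vector obtained by putting the isometry |i⟩ ↦ |0⟩⊗|i⟩ in the slots of S, and O_x in the others.

For inputs x,y, put B_{xy} = O_x†O_y − I. The map

$$\rho\mapsto O_y\rho O_x^\dagger-\operatorname{Tr}(B_{xy}\rho)\,|0\rangle\langle0|$$

preserves trace. Put it in every slot of (1) and expand using (7):

$$1=\sum_{S\subseteq[T]}(-1)^{|S|}\langle\psi_x^S|B_{xy}^{\otimes S}|\psi_y^S\rangle. \tag{8}$$

Let Γ be an adversary matrix with ‖Γ∘Δ_a‖ ≤ 1 for all a. Let α be a real unit vector with |αᵀΓα| = ‖Γ‖. Multiply (8) by α_xα_yΓ_{xy} and sum over x,y. The left side then has absolute value ‖Γ‖. We bound the right side with the standard inequality

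$$\Big|\sum_{x,y}C_{xy}\langle u_x,v_y\rangle\Big|\le\|C\|\Big(\sum_x\|u_x\|^2\Big)^{1/2}\Big(\sum_y\|v_y\|^2\Big)^{1/2}. \tag{9}$$

**The term S = ∅.** Split ψ_x^∅ = c_x+e_x into its correct and incorrect outcomes. If f(x) ≠ f(y), then ⟨ψ_x^∅,ψ_y^∅⟩ = ⟨c_x,e_y⟩+⟨e_x,c_y⟩. Put η = Σα_x²‖e_x‖² ≤ 1/3. By (9), this term contributes at most 2√(η(1−η))‖Γ‖ ≤ (2√2/3)‖Γ‖.

**The terms S ≠ ∅.** Expand all but one of the factors B_{xy}. This gives 2^{|S|−1} terms ±⟨u_x|B_{xy}|v_y⟩, where u_x and v_y are unit vectors that depend only on x and only on y, respectively. Moreover,

$$B_{xy}=-2\sum_a\Delta_a(x,y)\,|a,-\rangle\langle a,-| .$$

Apply (9) with C = Γ∘Δ_a, then Cauchy–Schwarz over a. Each of these terms contributes at most 2.

Altogether, (1−2√2/3)‖Γ‖ ≤ Σ_{S≠∅} 2^{|S|} < 3^T. The adversary bound gives Q(f) = O(3^T). ∎

## 8. Proof of Theorem 3

A deterministic process can find a short unambiguous certificate while occupying only the slots that the certificate reads. The other slots can then be used on another instance.

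We obtain such certificates from the cheat sheets of Aaronson, Ben-David and Kothari [ABK]. They construct a total function g on Õ(n²) bits with certificate complexity C = Õ(n) and Q(g) = Ω̃(n²). Tildes hide polylogarithmic factors.

### The function

Let c = ⌈K log n⌉ for a large constant K. A *block* consists of c inputs x¹,…,x^c to g and one cell for each e ∈ {0,1}^c. A cell has B = Õ(n) bits, which encode a payload bit and c partial assignments of size at most C.

Cell e is *valid* if, for every j, its j-th assignment agrees with x^j and forces g to equal e_j. Only the cell e* = (g(x^j))_j can be valid.

Let h be the partial function that returns the payload of the valid cell. On n blocks, let F be the XOR of the values of h if all are defined, and 0 otherwise.

### Lower bound

We follow [ABK]. Suppose h has an algorithm with q ≤ Q(g) queries. For any x¹,…,x^c, compare the block whose cells are all blank with the two blocks in which only e* is filled, validly, with payload 0 or 1. One of the latter two final states is at distance at least 1/6 from the first. The hybrid argument then finds e* with probability Ω(1/q²).

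The strong direct product theorem [LR] gives an absolute constant γ > 0 such that γcQ(g) queries compute c copies of g with worst-case success probability at most 2^{-γc}. For large K this is a contradiction.

Hence Q(h) > Q(g), and Q(F) = Ω(nQ(h)) = Ω̃(n³).

### A deterministic process

A *tile* assigns an address and a bit to some of the slots. A tuple μ = (μ_k) of functions from addresses to bits *matches* a tile if each assigned slot k maps its address to its bit. We build a family of tiles such that every μ matches exactly one.

For the first block, give each bit of x¹,…,x^c its own slot. Give each of the B positions in a cell one slot, shared by all cells. This takes P = Õ(n²) slots. Reading each bit through its slot, any μ defines a virtual block. Use two kinds of tile:

- A *small* tile specifies the contents of a valid cell and the input bits that the cell names. It uses at most B+cC slots.
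- A *large* tile specifies all of x¹,…,x^c and an invalid content of e*.

Every μ matches exactly one of these tiles.

Large tiles are final. Extend each small tile by the tiles for the next block, built on the first P slots that it leaves unused. Continue through all n blocks. By induction, every μ matches exactly one final tile, and

$$T=P+(n-1)(B+cC)=\tilde O(n^2)$$

slots suffice. When every μ_k is the actual input, the matching tile determines F.

Give each unused slot of a tile a dummy address, and split the tile according to its answer. Constant functions μ_k now show that each o ∈ {0,1}^T is the bit pattern of exactly one tile. Let w(o) be the addresses of that tile. Then for every μ, the equation o = μ(w(o)) has exactly one solution.

### Making it unitary

We use the reversible extension of [BCRWZ] and check quantum validity directly. Encode addresses as bit strings, and let X^a add a to the address register. Let z = (z_k) range over the basis states of H^{⊗T}, and let o(z) be their answer bits. For unitaries U_k on H and a private ancilla, define

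$$\Psi(U_1,\dots,U_T)=\sum_z|z\rangle\otimes\bigotimes_k\langle z_k|U_kX^{w_k(o(z))}.$$

This is a square matrix, linear in each U_k. It satisfies

$$\Psi^\dagger\Psi=\sum_o\bigotimes_kE_k(o_k\mid w_k(o)),\qquad E_k(b\mid a)=X^aU_k^\dagger\,|b\rangle\langle b|\,U_kX^a,$$

where |b⟩⟨b| acts on the answer qubit. Note that E_k(0|a)+E_k(1|a) = I.

In a product state, the expectation of Ψ†Ψ is the expected number of solutions of o = μ(w(o)) for suitable independent random functions μ_k. So it equals 1. An operator with expectation 1 in every product state is the identity, so Ψ is unitary.

With the oracle in every slot, Ψ maps |0⟩ to the matching tile, from which F is read. ∎

## 9. Consequences and limits

### The unit-sphere semantics

In the realizability model of [DGMV] and [DM, §3.3], the type ♯A consists of the norm-1 linear combinations of values of A. An abstraction belongs to A → B if it sends every value of A to a term that reduces to a value of B.

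**Corollary 9.** For all large m divisible by 3, there is a closed term t of size poly(m) that realizes a type

$$(\sharp\mathbb B^{r}\to\sharp\mathbb B^{r})\to\sharp\mathbb B^{r'}$$

and calls its argument O(m) times on each branch of its evaluation. No quantum circuit with at most 2^{√m/4} black-box calls to f prepares the state t f within trace distance 1/2 for every unitary f. This holds even if inverse and controlled calls are allowed.

*Proof.* Use the first system of Section 6. Let u be a polynomial-size term that reduces to the uniform superposition on Θ. Write "let x = s in s′" for (λx.s′)s. Define

```
t = λf. let θ  = u in
        let y₁ = f(a₁(θ),0) in … let y_T = f(a_T(θ),0) in
        if Σ_k lastbit(y_k)·g_k = ℓ(θ)
        then 2^{m/2}·(θ,y₁,…,y_T) else 0·(θ,y₁,…,y_T)
```

Variables are bound to basis values, so the address maps and the test are ordinary Boolean computations of polynomial size.

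Any f of the argument type sends basis values to unit vectors. The squared norm of the normal form of t f is therefore the left side of (4), which equals 1. So t realizes the stated type.

Every O_x is definable by case distinction. For f = O_x, measuring θ in t f gives a solution for x. An inverse or controlled call to O_x costs one query. Now apply Lemma 6 and (6). ∎

The model makes the typing of t a valid rule. So any extension of Lambda-S₁ that compiles to circuits with polynomial overhead in calls must reject some programs that the model accepts.

### The partition bound

The process of Theorem 1(a) puts nonnegative weights on subcubes of codimension T+1. The weights sum to 1 at every input, and all subcubes containing a promised input carry the correct output. Hence the logarithm of the query partition bound of Jain and Klauck [JK] is at most 2(T+1).

For partial functions, that bound can thus be exponentially smaller than even quantum query complexity. Its public-coin variant is quadratically tight for randomized query complexity [JLV].

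The same weights give a bounded polynomial of degree at most T+1 that represents f, so the polynomial method cannot prove our lower bound. An exponential gap between degree and Q was first shown by Ambainis and Belovs [AB].

### What remains open

I do not claim that the processes of Theorems 1 and 2 are purifiable or physically realizable. For unitary processes, the worst-case overhead on Boolean functions lies between Ω̃(T^{3/2}) and O(3^T). Whether it is polynomial remains open.

## References

- [AB] A. Ambainis, A. Belovs. An exponential separation between quantum query complexity and the polynomial degree. CCC 2023.
- [ABK] S. Aaronson, S. Ben-David, R. Kothari. Separations in query complexity using cheat sheets. STOC 2016.
- [AFNB] M. Araújo, A. Feix, M. Navascués, Č. Brukner. A purification postulate for quantum mechanics with indefinite causal order. Quantum 1, 10 (2017).
- [AMP24] A. Abbott, M. Mhalla, P. Pocreau. Quantum query complexity of Boolean functions under indefinite causal order. Phys. Rev. Research 6, L032020 (2024).
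- [AMP25] A. Abbott, M. Mhalla, P. Pocreau. Classical and quantum query complexity of Boolean functions under indefinite causal order. QPL 2025, arXiv:2506.05187.
- [B+] J. Bavaresco et al. Simulating the quantum switch with quantum circuits is computationally hard. Nature Communications (2025).
- [BBBV] C. Bennett, E. Bernstein, G. Brassard, U. Vazirani. Strengths and weaknesses of quantum computing. SIAM J. Comput. 26 (1997).
- [BCRWZ] Ä. Baumeler, F. Costa, T. Ralph, S. Wolf, M. Zych. Reversible time travel with freedom of choice. Class. Quantum Grav. 36 (2019).
- [BFW] Ä. Baumeler, A. Feix, S. Wolf. Maximal incompatibility of locally classical behavior and global causal order in multiparty scenarios. Phys. Rev. A 90, 042106 (2014).
- [CDPV] G. Chiribella, G. M. D'Ariano, P. Perinotti, B. Valiron. Quantum computations without definite causal structure. Phys. Rev. A 88, 022318 (2013).
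- [DGMV] A. Díaz-Caro, M. Guillermo, A. Miquel, B. Valiron. Realizability in the unitary sphere. LICS 2019.
- [DM] A. Díaz-Caro, O. Malherbe. Quantum control in the unitary sphere: Lambda-S₁ and its categorical model. LMCS 18(3):32 (2022).
- [HLS] P. Høyer, T. Lee, R. Špalek. Negative weights make adversaries stronger. STOC 2007.
- [JK] R. Jain, H. Klauck. The partition bound for classical communication complexity and query complexity. CCC 2010.
- [JLV] R. Jain, T. Lee, N. Vishnoi. A quadratically tight partition bound for classical communication complexity and query complexity. arXiv:1401.4512.
- [KRSW] S. Kopparty, N. Ron-Zewi, S. Saraf, M. Wootters. Improved decoding of folded Reed–Solomon and multiplicity codes. FOCS 2018.
- [LMRSS] T. Lee, R. Mittal, B. Reichardt, R. Špalek, M. Szegedy. Quantum query complexity of state conversion. FOCS 2011.
- [LR] T. Lee, J. Roland. A strong direct product theorem for quantum query complexity. Computational Complexity 22 (2013).
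- [MB] R. Mothe, J. Bavaresco. Efficient quantum-circuit simulation of classical control of computational order. arXiv:2611.17454.
- [NN] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. SIAM J. Comput. 22 (1993).
- [OCB] O. Oreshkov, F. Costa, Č. Brukner. Quantum correlations with no causal order. Nature Communications 3, 1092 (2012).
- [Re] B. Reichardt. Reflections for quantum query algorithms. SODA 2011.
- [Sh] O. Shmueli. What can be computed with indefinite causal structure? arXiv:2610.40573.
- [YZ] T. Yamakawa, M. Zhandry. Verifiable quantum advantage without structure. J. ACM 71 (2024).
- [Zh] M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.
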